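\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LO}{\mathrm{LO}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\numberwithin{rem}{section}

\title[Group laws and local indicability]{Group laws and local indicability\\ of left-orderable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use random walks to determine which finitely generated groups with a law act on the real line without a global fixed point.

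First, we prove that every left-orderable group satisfying a nontrivial law is locally indicable. This answers a question recorded by Navas and by Deroin--Navas--Rivas. It is the case of Linnell's conjecture in which free subgroups are excluded by a law.

Second, we show that every left order on such a group has a Conradian order in the closure of its conjugacy class.

Third, we prove the alternative from which both statements follow: if a finitely generated group acts on the line without a global fixed point, then either it maps onto $\Z$, or independent random products of length $n$ satisfy, with high probability, no relation of length at most $e^{cn}$.

As an application, left-orderable $d$-Engel groups are nilpotent for every $d$. The proof carries the block-swap argument of Hou, Izeki, Ji, Karlsson and Wu from CAT(0) spaces to the line, with contraction of intervals in the role of positive drift.
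\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
A group is \emph{left-orderable} if it carries a total order invariant under left multiplication. For countable groups this is equivalent to having a faithful action on $\R$. Throughout, actions on $\R$ are by increasing homeomorphisms. A group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$.

Locally indicable groups are left-orderable by a theorem of Burns and Hale \cite{BH}. The converse fails, as shown by Thurston \cite{Thu} and Bergman \cite{Ber}, and there are even finitely generated simple left-orderable groups \cite{HL}. The converse does hold for solvable groups, by Chiswell and Kropholler \cite{CK}, and for all amenable groups, by Morris \cite{Mor}. Linnell \cite{Lin} conjectured that it holds for all groups without nonabelian free subgroups.

Besides amenability, the classical reason for a group to have no such subgroups is a \emph{law}: a nontrivial element $w$ of a free group $F_k$ such that $w(g_1,\dots,g_k)=e$ for all $g_1,\dots,g_k$ in the group. Our first theorem settles this case.

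\begin{thm}\label{thm:main}
Every left-orderable group that satisfies a law is locally indicable.
\end{thm}

This answers a question recorded in \cite{Nav} and \cite{DNR}. Morris's theorem does not apply, since groups with a law can be nonamenable \cite{Ad}. For laws of the form $u=v$ with $u,v$ positive words, the statement follows from the work of Longobardi, Maj and Rhemtulla \cite{LMR}. To our knowledge it was open for general laws, and already for the Engel laws.

The second theorem concerns an individual order. We identify a left order on $G$ with its positive cone $P=\{g:g>e\}$. The left orders form a compact space $\LO(G)\subset\{0,1\}^G$, on which $G$ acts by conjugation. An order is \emph{Conradian} if for all $f,g>e$ there is $n\geq1$ with $fg^n>g$.

\begin{thm}\label{thm:conrad}
Let $G$ be a group that satisfies a law. For every $P\in\LO(G)$, the closure of $\{gPg^{-1}:g\in G\}$ contains a Conradian order.
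\end{thm}

Both theorems are deduced from an alternative that holds for arbitrary finitely generated groups. Suppose that $\Gamma$ acts on $\R$. We call a nonzero homomorphism $\chi\colon\Gamma\to\R$ a \emph{limit character} of the action if, for every finite set $F\subset\{\chi>0\}$, every orbit contains a point $x$ with $gx>x$ for all $g\in F$. For the affine action generated by $x\mapsto2x$ and $x\mapsto x+1$, for instance, the logarithm of the slope is a limit character. A probability measure on $\Gamma$ is \emph{admissible} if it is symmetric and its support is a finite generating set.

\begin{thm}[Alternative for actions on the line]\label{thm:alt}
Let a finitely generated group $\Gamma$ act on $\R$ without a global fixed point, and let $\mu$ be an admissible measure. Then at least one of the following holds.
\begin{itemize}
\item[{\rm (1)}] The action has a limit character. In particular, $\Gamma$ maps onto $\Z$.
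\item[{\rm (2)}] There are $c>0$ and $n_1$ with the following property. If $n\geq n_1$ and $a_1,\dots,a_k$ are independent with distribution $\mu^{*n}$, then with probability at least $1-k^2e^{-cn}$ we have $w(a_1,\dots,a_k)\neq e$ for every nontrivial reduced word $w$ of length at most $e^{cn}$.
\end{itemize}
\end{thm}

The action need not be faithful, and no regularity is assumed. We do not prove Linnell's conjecture in full, since (2) does not produce a free subgroup; see Remark \ref{rem:free}.

\subsection{Some corollaries}
The proofs are in Section \ref{sec:cons}.

\subsubsection{Engel groups}
A group is \emph{$d$-Engel} if it satisfies the law $[x,y,\dots,y]=e$, with $y$ repeated $d$ times. Whether left-orderable $d$-Engel groups are nilpotent is a known question, see \cite{DNR}. Longobardi and Maj \cite{LM} answered it for $d=4$.

\begin{cor}\label{cor:engel}
Every left-orderable $d$-Engel group is nilpotent, of class bounded in terms of $d$.
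\end{cor}

\subsubsection{Actions on the line and on the circle}
In the presence of a law, whether a group can act without a fixed point is decided by its abelianization.

\begin{cor}\label{cor:fix}
Let $\Gamma$ be a finitely generated group that satisfies a law.
\begin{itemize}
\item[{\rm (1)}] Every action of $\Gamma$ on $\R$ has a global fixed point if and only if $\Gamma/[\Gamma,\Gamma]$ is finite.
\item[{\rm (2)}] If $\Gamma$ is an infinite subgroup of $\mathrm{Homeo}_+(S^1)$, then a subgroup of finite index in $\Gamma$ maps onto $\Z$.
\end{itemize}
\end{cor}

\subsubsection{Probabilistic laws and short relations}
Laws that hold with positive probability along a random walk were studied by Amir, Blachar, Gerasimova and Kozma \cite{ABGK}. Goffer and Greenfeld \cite{GG} showed that a group can satisfy such a law without satisfying any genuine law. For indicability, much less than positive probability suffices.

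\begin{cor}\label{cor:prob}
A nontrivial finitely generated left-orderable group $\Gamma$ maps onto $\Z$ under either of the following hypotheses.
\begin{itemize}
\item[{\rm (i)}] For some nontrivial $w\in F_k$ and some admissible $\mu$,
\[
\limsup_{n\to\infty}\PP\bigl(w(a_1,\dots,a_k)=e\bigr)^{1/n}=1,
\]
where the $a_i$ are independent with distribution $\mu^{*n}$.
\item[{\rm (ii)}] There is a function $r(n)=e^{o(n)}$ such that any two elements of word length at most $n$ satisfy a nontrivial relation of length at most $r(n)$.
\end{itemize}
\end{cor}

\subsection{Methods}
The central idea comes from the block-swap lemma of Hou, Izeki, Ji, Karlsson and Wu \cite[\S3.2]{HIJKW}. They consider two independent long blocks $u,v$ of a random walk with positive drift on a CAT(0) space. The pairs $(u,v)$ and $(v,u)$ have the same distribution, so the products $uv$ and $vu$ are nearly straight at the same time. A relation $(uv)^q=e$ then yields a closed local geodesic in an ultralimit. The strength of the argument is that only \emph{adjacent} blocks need to be independent, however often each block recurs in the relation.

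We keep this scheme and replace the geometry. On the line, a long random block is close to a staircase function. The counterpart of a straight corner is that the values taken on the steps of one block avoid the jumps of the next. If this happens at all junctions of a word, then the word shrinks an interval and so is not a relation. This is Lemmas \ref{lem:swap} and \ref{lem:chain}. It is a finite form of the ping-pong argument that Margulis \cite{Mar} used on the circle.

The new difficulty is that the line is not compact. Which step an orbit reaches depends on all the blocks, so we have to control all steps in a large window at once. This requires contraction with a rate, uniformly along the line, which is Proposition \ref{prop:contract}. Contraction in the absence of an invariant measure is known on compact spaces, see Baxendale \cite{Bax} and, for circle homeomorphisms, Malicet \cite{Mal}. Our proof compares a forward and a backward martingale, in the spirit of \cite{LZ}.

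The other ingredients are taken from the literature. They are the harmonic coordinates of Deroin, Kleptsyn, Navas and Parwani \cite{DKNP}, the compact space of translates of an action introduced by Deroin \cite{Der}, and the recurrence argument of Morris \cite{Mor}.

\section{Dynamics on the line}\label{sec:line}
Here $\Gamma$ is a finitely generated group and $\mu$ is an admissible measure with support $S$. We write $|A|$ for the Lebesgue measure of $A\subset\R$.

\subsection{Harmonic coordinates}
An action of $\Gamma$ on $\R$ is \emph{harmonic} if
\begin{equation}\label{eq:harm}
\sum_{s\in S}\mu(s)\,s(x)=x\qquad\text{for all }x\in\R,
\end{equation}
and \emph{minimal} if all orbits are dense.

\begin{thm}[Deroin--Kleptsyn--Navas--Parwani]\label{thm:DKNP}
Let $\Gamma$ act on $\R$ without a global fixed point and without a closed discrete orbit. Then there are a minimal harmonic action of $\Gamma$ on $\R$ and a continuous nondecreasing surjection $\pi\colon\R\to\R$ that is equivariant from the given action to the harmonic one.
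\end{thm}

This is \cite[\S8]{DKNP}, applied after collapsing the gaps of the minimal invariant set; see also \cite{DNR}. For the rest of this section we fix a minimal harmonic action. The following bounds are also due to \cite{DKNP}, and we recall the proof.

\begin{lem}\label{lem:bounds}
There is $L\geq1$ such that every $s\in S$ is $L$-bi-Lipschitz and
\[
L^{-1}\leq\max_{s\in S}|sx-x|\leq L\qquad\text{for all }x\in\R.
\]
\end{lem}

\begin{proof}
For $x<y$ we have $\sum_s\mu(s)(sy-sx)=y-x$, and all terms are positive. As $S=S^{-1}$, every $s\in S$ is $L_0$-bi-Lipschitz with $L_0=1/\min_{s\in S}\mu(s)$. The function
\[
A_s(x)=\int_{s^{-1}x}^{x}(sy-x)\,dy
\]
is locally Lipschitz, with derivative $sx+s^{-1}x-2x$ almost everywhere. By \eqref{eq:harm} and the symmetry of $\mu$, the sum $\sum_s\mu(s)A_s$ is a constant $A$. The bi-Lipschitz bound gives
\[
\frac{|x-s^{-1}x|^2}{2L_0}\leq A_s(x)\leq\frac{L_0|x-s^{-1}x|^2}{2}.
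\]
Hence $2A/L_0\leq\sum_s\mu(s)|sx-x|^2\leq2AL_0$ for all $x$. Finally, $A>0$ because the action is not trivial.
\end{proof}

\subsection{Limits of an action}
Consider all actions $\sigma$ of $\Gamma$ on $\R$ that obey the bounds of Lemma \ref{lem:bounds}, with the topology of locally uniform convergence of the generators. By the Arzel\`a--Ascoli theorem they form a compact metrizable space. It carries the continuous flow $\sigma\mapsto\sigma_t$ given by
\[
\sigma_t(g)(y)=\sigma(g)(y+t)-t.
\]
Let $\rho$ denote our fixed action, and let $\D$ be the closure of $\{\rho_x:x\in\R\}$. For $g\in\Gamma$ and $\sigma\in\D$, put
\[
g\cdot\sigma=\sigma_{\sigma(g)(0)}.
\]
This is continuous in $\sigma$, and $g\cdot\rho_x=\rho_{gx}$. By density it defines an action of $\Gamma$ on $\D$ by homeomorphisms. The two cases of Theorem \ref{thm:alt} will come from the presence or absence of an invariant measure on $\D$.

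The next proposition is Morris's argument \cite{Mor} in the setting of \cite{Der}. It uses the H\"older--Conrad theorem \cite{Con}: a left-ordered group in which the powers of each positive element are unbounded above is order-isomorphic to a subgroup of $\R$.

\begin{prop}\label{prop:character}
If $\Gamma$ preserves a Borel probability measure on $\D$, then $\rho$ has a limit character.
\end{prop}

\begin{proof}
Since $\Gamma$ is countable, Poincar\'e recurrence gives a point $\sigma\in\D$ that is recurrent under every $g\in\Gamma$. Write $o(g)=\sigma(g)(0)$. If $g^{n_j}\cdot\sigma\to\sigma$ with $n_j\to\infty$, then
\[
o(g^{n_j+1})-o(g^{n_j})=(g^{n_j}\cdot\sigma)(g)(0)\longrightarrow o(g).
\]
Suppose that $o(g)>0$. The increasing sequence $o(g^n)$ cannot converge, so $o(g^n)\to+\infty$. The same reasoning for $g^{-1}$ gives $o(g^{-n})\to-\infty$. Thus $\sigma(g)$ has no fixed point. Passing to inverses, the same is true when $o(g)<0$.

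The stabilizer $N$ of $0$ therefore consists exactly of those $g$ for which $\sigma(g)$ has a fixed point, so it is normal. It is proper, by the lower bound in Lemma \ref{lem:bounds}. Declaring $gN<hN$ when $o(g)<o(h)$ defines a left order on $\Gamma/N$, and we have just seen that the H\"older--Conrad theorem applies to it. We obtain a nonzero homomorphism $\chi\colon\Gamma\to\R$ such that $\chi(g)>0$ if and only if $o(g)>0$.

Let $F\subset\{\chi>0\}$ be finite. The condition that all elements of $F$ move $0$ to the right is open in $\D$. It holds for $\sigma$, hence for some $\rho_x$. So the open set $\{x:gx>x\text{ for all }g\in F\}$ is nonempty, and by minimality it meets every orbit.
\end{proof}

\begin{lem}\label{lem:HB}
If $\Gamma$ preserves no Borel probability measure on $\D$, then there are bounded uniformly continuous functions $\varphi_s\colon\R\to\R$, $s\in S$, such that
\begin{equation}\label{eq:phi}
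\sum_{s\in S}\mu(s)\bigl(\varphi_s(sx)-\varphi_s(x)\bigr)\geq5\qquad\text{for all }x\in\R.
\end{equation}
\end{lem}

\begin{proof}
Let $V\subset C(\D)$ be the linear space of all functions $\sum_s\mu(s)(f_s\circ s-f_s)$ with $f_s\in C(\D)$. Suppose that $V$ misses the open convex cone of strictly positive functions. The Hahn--Banach theorem then gives a nonzero continuous functional that vanishes on $V$ and is nonnegative on this cone. It is represented by a positive measure invariant under every $s\in S$, contrary to the hypothesis.

So $V$ contains a strictly positive function, and after scaling a function that is at least $5$. Put $\varphi_s(x)=f_s(\rho_x)$. These functions are bounded and uniformly continuous, since $\D$ is compact and the flow is continuous.
\end{proof}

\subsection{Contraction of intervals}\label{ssec:contract}
In this subsection we assume that $\Gamma$ preserves no Borel probability measure on $\D$. Take the functions of Lemma \ref{lem:HB}, and put
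\[
M=\max_{s\in S}\|\varphi_s\|_\infty,\qquad\bar\varphi=\sum_{s\in S}\mu(s)\varphi_s .
\]
Choose $\eta\in(0,1]$ such that $|\varphi_s(x)-\varphi_s(y)|\leq1$ for all $s\in S$ whenever $|x-y|\leq\eta$. Let $X_1,X_2,\dots$ be independent with distribution $\mu$, and let $Z_t=X_t\cdots X_1$.

The first step shows that an orbit with a prescribed starting point can rarely follow an orbit with a prescribed endpoint.

\begin{lem}\label{lem:shadow}
Let $x,y\in\R$ and $n\geq2M$. For $0\leq t\leq n$, put $x_t=Z_tx$ and $y_t=Z_tZ_n^{-1}y$. Then
\[
\PP\bigl(|x_t-y_t|\leq\eta\text{ for all }0\leq t\leq n\bigr)\leq2e^{-n/(2M^2)}.
\]
\end{lem}

\begin{proof}
Consider the sums
\[
A=\sum_{t=1}^n\bigl(\varphi_{X_t}(x_t)-\bar\varphi(x_{t-1})\bigr),\qquad
B=\sum_{t=1}^n\bigl(\varphi_{X_t}(y_t)-\bar\varphi(y_t)\bigr).
\]
Given $X_1,\dots,X_{t-1}$, the $t$-th term of $A$ has mean at least $5$ by \eqref{eq:phi}, and it ranges in an interval of length $2M$. The point $y_t=X_{t+1}^{-1}\cdots X_n^{-1}y$ depends only on $X_{t+1},\dots,X_n$. Given these variables, the $t$-th term of $B$ has mean $0$, and it also ranges in an interval of length $2M$. We apply the Azuma--Hoeffding inequality to $A$ in forward time and to $B$ in reversed time, and get
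\[
\PP(A\leq4n)\leq e^{-n/(2M^2)},\qquad\PP(B\geq n)\leq e^{-n/(2M^2)}.
\]
If $|x_t-y_t|\leq\eta$ for all $t$, then
\[
A=\sum_{t=1}^n\bigl(\varphi_{X_t}(x_t)-\bar\varphi(x_t)\bigr)+\bar\varphi(x_n)-\bar\varphi(x_0)\leq B+2n+2M\leq B+3n,
\]
so that $A\leq4n$ or $B\geq n$.
\end{proof}

\begin{prop}\label{prop:contract}
There are $\alpha>0$ and $n_0$ such that, for every $n\geq n_0$, every compact interval $I$ and every $\varepsilon>0$,
\[
\PP\bigl(|Z_nI|>\varepsilon\bigr)\leq\frac{|I|}{\eta}+\frac{e^{-\alpha n}}{\varepsilon}.
\]
\end{prop}

\begin{proof}
By \eqref{eq:harm}, the lengths $|Z_tI|$ form a nonnegative martingale. Let $E$ be the event that $|Z_tI|\leq\eta$ for all $0\leq t\leq n$. The maximal inequality gives $\PP(E^c)\leq|I|/\eta$.

Fix $x\in I$, and let $y\in\R$. Suppose that $E$ occurs and that $y\in Z_nI$. Then $x_t$ and $y_t$ both lie in $Z_tI$ for every $t\leq n$, so the event of Lemma \ref{lem:shadow} occurs. Moreover $|y-x|\leq Ln+1$ by Lemma \ref{lem:bounds}. Hence, for $n\geq2M$,
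\[
\EE\bigl[\,|Z_nI|\,\mathbf 1_E\bigr]=\int_\R\PP\bigl(E\cap\{y\in Z_nI\}\bigr)\,dy\leq4(Ln+1)e^{-n/(2M^2)}.
\]
With $\alpha=1/(4M^2)$, the right side is at most $e^{-\alpha n}$ once $n$ exceeds a bound that depends only on $L$ and $M$. Markov's inequality completes the proof.
\end{proof}

\section{Groups with a law acting on the line}

\subsection{Overview}
The conjecture that motivates this section is the following.

\begin{conjecture}[Linnell \cite{Lin}]
A left-orderable group without nonabelian free subgroups is locally indicable.
\end{conjecture}

In Morris's proof of the amenable case, amenability serves only to supply an invariant measure. We show that a law supplies one as well, on the space $\D$. Indeed, if there is no invariant measure, then Proposition \ref{prop:contract} holds, and we deduce from it that random elements satisfy no short relation.

\subsection{A key lemma}\label{ssec:key}
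We keep the assumptions and notation of subsection \ref{ssec:contract}. Fix an integer $m\geq n_0$, and put
\[
R=\lfloor e^{\alpha m/8}\rfloor,\qquad\delta=R^{-2},\qquad\varepsilon=\tfrac14R^{-5},\qquad C=\eta^{-1}+4.
\]
Divide $[-R,R]$ into $2R^3$ closed intervals $[j\delta,(j+1)\delta]$, which we call \emph{cells}. For $g\in\Gamma$, a cell $J$ is \emph{$g$-good} if $|gJ|\leq\varepsilon$, and \emph{$g$-bad} otherwise. Let $K(g)$ be the union of the $g$-good cells. Then
\begin{equation}\label{eq:small}
|gK(g)|\leq2R^3\varepsilon=\delta/2.
\end{equation}
We write $g\rightsquigarrow h$ if
\[
gK(g)\cap[-R,R]\subset K(h).
\]
A \emph{block} is a random element with distribution $\mu^{*p}$ for some $p\geq m$. Since $\mu$ is symmetric, the inverse of a block is a block. By Proposition \ref{prop:contract} and the inequality $e^{-\alpha m}\leq R^{-8}$, every block $u$ and every cell $J$ satisfy
\begin{equation}\label{eq:bad}
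\PP(J\text{ is }u\text{-bad})\leq\eta^{-1}R^{-2}+4R^{-3}\leq CR^{-2}.
\end{equation}

\begin{lem}[Block-swap lemma on the line]\label{lem:swap}
If $u$ and $v$ are independent blocks, then each of the relations
\[
u^{\pm1}\rightsquigarrow v^{\pm1},\qquad v^{\pm1}\rightsquigarrow u^{\pm1}
\]
fails with probability at most $6C^2/R$.
\end{lem}

\begin{proof}
The hypothesis is unchanged if we swap $u$ and $v$ or invert either of them. So it is enough to treat $u\rightsquigarrow v$.

Let $b$ be the number of $u$-bad cells. By \eqref{eq:bad}, $\EE b\leq2CR$. The set $K(u)$ is a union of at most $b+1$ intervals. By \eqref{eq:small}, the image of each of them under $u$ is an interval of length at most $\delta/2$, and so meets at most two cells. Thus $uK(u)\cap[-R,R]$ is covered by a family of at most $2(b+1)$ cells that is determined by $u$. If all these cells are $v$-good, then $u\rightsquigarrow v$.

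Now condition on $u$ and apply \eqref{eq:bad} to $v$. The probability of failure is at most
\[
2(\EE b+1)\,CR^{-2}\leq2(2CR+1)\,CR^{-2}\leq6C^2/R.\qedhere
\]
\end{proof}

The passage from adjacent pairs to a whole word is deterministic. It takes the place of the fact, used in \cite{HIJKW}, that a CAT(0) space has no closed local geodesic.

\begin{lem}\label{lem:chain}
Let $g_1,\dots,g_q\in\Gamma$ have word length at most $n$ with respect to $S$, where $q\geq1$ and $qLn+1\leq R$. Suppose that the cell $J_0=[0,\delta]$ is $g_1$-good and that $g_i\rightsquigarrow g_{i+1}$ for $1\leq i<q$. Then $g_q\cdots g_1\neq e$.
\end{lem}

\begin{proof}
Put $J_i=g_i\cdots g_1J_0$. Each $g_i$ moves points by at most $Ln$, so every $J_i$ lies in $[-R,R]$. We have $J_0\subset K(g_1)$. If $J_{i-1}\subset K(g_i)$ and $i<q$, then
\[
J_i\subset g_iK(g_i)\cap[-R,R]\subset K(g_{i+1}).
\]
By induction, $J_q\subset g_qK(g_q)$. Now \eqref{eq:small} gives $|J_q|\leq\delta/2<|J_0|$.
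\end{proof}

\subsection{Proof of Theorem \ref{thm:alt}}
\begin{proof}
Suppose first that the action has a closed discrete orbit. This orbit is unbounded in both directions, as there is no global fixed point. Enumerate it increasingly as $(z_j)_{j\in\Z}$. Then $gz_j=z_{j+\chi(g)}$ for a nonzero homomorphism $\chi\colon\Gamma\to\Z$. If $\chi(g)>0$, then $gx>x$ for all $x\in\R$. So $\chi$ is a limit character.

Otherwise, let $\rho$ and $\pi$ be the harmonic action and the map given by Theorem \ref{thm:DKNP}. The map $\pi$ sends orbits onto orbits, and $\pi(gx)>\pi(x)$ implies $gx>x$. Hence a limit character of $\rho$ is also one of the given action. If $\Gamma$ preserves a probability measure on $\D$, then (1) follows from Proposition \ref{prop:character}. Note that the image of a limit character is a nontrivial finitely generated subgroup of $\R$, so it maps onto $\Z$.

It remains to prove (2) when there is no such measure. Let $n$ be large, and use subsection \ref{ssec:key} with $m=\lfloor n/2\rfloor$. We may realize the random elements $a_i$ as
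\[
a_i=v_iu_i\qquad(1\leq i\leq k),
\]
where the $2k$ variables $u_i,v_i$ are independent, $u_i$ has distribution $\mu^{*m}$, and $v_i$ has distribution $\mu^{*(n-m)}$. Let $\Omega$ be the event that the following two conditions hold:
\begin{itemize}
\item the cell $J_0$ is good for each of the $4k$ blocks $u_i^{\pm1},v_i^{\pm1}$;
\item $g\rightsquigarrow h$ whenever $g$ and $h$ are among these blocks and come from two different variables.
\end{itemize}
By \eqref{eq:bad} and Lemma \ref{lem:swap},
\[
\PP(\Omega^c)\leq\frac{4kC}{R^2}+16k^2\cdot\frac{6C^2}{R}\leq\frac{100k^2C^2}{R}.
\]

Let $w$ be a reduced word of length $\ell\geq1$. Substituting $a_i=v_iu_i$ and $a_i^{-1}=u_i^{-1}v_i^{-1}$ writes $w(a_1,\dots,a_k)$ as a product $g_{2\ell}\cdots g_1$ of blocks. Two adjacent factors could come from the same variable only at a subword $a_ia_i^{-1}$ or $a_i^{-1}a_i$, and $w$ has no such subword. On $\Omega$, Lemma \ref{lem:chain} therefore gives $w(a_1,\dots,a_k)\neq e$ for all such $w$ with $2\ell Ln+1\leq R$.

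Put $c=\alpha/20$. Since $R\geq\frac12e^{\alpha(n-1)/16}$, there is $n_1$, independent of $k$, such that
\[
100C^2/R\leq e^{-cn}\quad\text{and}\quad2Lne^{cn}+1\leq R\qquad\text{for all }n\geq n_1.
\]
This proves (2).
\end{proof}

\begin{rem}\label{rem:free}
The relation $\rightsquigarrow$ gives information only inside $[-R,R]$, and very long words can carry $J_0$ out of this window. This is why the argument stops at words of exponential length and does not yield a free subgroup.
\end{rem}

\subsection{Proof of Theorem \ref{thm:main}}
We use the standard \emph{dynamical realization} of an order, see \cite{Gh,DNR}. If $H$ is a nontrivial countable left-ordered group, then $H$ acts on $\R$ without a global fixed point in such a way that
\begin{equation}\label{eq:real}
g<h\iff g(0)<h(0)\qquad(g,h\in H).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G$ be left-orderable and satisfy a law $w\in F_k$. Let $\Gamma$ be a nontrivial finitely generated subgroup, and apply Theorem \ref{thm:alt} to a dynamical realization of $\Gamma$. If (2) held, then for large $n$ we would have $w(a_1,\dots,a_k)\neq e$ with positive probability, which is absurd. So (1) holds, and $\Gamma$ maps onto $\Z$.
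\end{proof}

\section{Conradian orders as limits of conjugates}
In this section $G$ is a group that satisfies a law. For $P\in\LO(G)$ and a subgroup $H\leq G$, let $\mathcal O_H(P)$ be the closure of $\{hPh^{-1}:h\in H\}$ in $\LO(G)$.

\begin{lem}\label{lem:cone}
Let $P\in\LO(G)$, and let $H\leq G$ be nontrivial and finitely generated. Then there are a nonzero homomorphism $\chi\colon H\to\R$ and an order $P'\in\mathcal O_H(P)$ such that every order in $\mathcal O_H(P')$ contains $\{\chi>0\}$.
\end{lem}

\begin{proof}
Take a dynamical realization of the restriction of $P$ to $H$. As in the preceding proof, it has a limit character $\chi$. By \eqref{eq:real}, for $g,h\in H$ the inequality $g(h(0))>h(0)$ is equivalent to $g\in hPh^{-1}$. Hence every finite subset of $\{\chi>0\}$ lies in $hPh^{-1}$ for some $h\in H$. By compactness, some $P'\in\mathcal O_H(P)$ contains all of $\{\chi>0\}$. The condition of containing this set is closed, and it is preserved under conjugation by $H$.
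\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conrad}]
For a finite set $F\subset G$, let $\mathcal C_F$ be the set of all $Q\in\LO(G)$ such that $g^{-1}fg^2\in Q$ whenever $f,g\in F\cap Q$. This set is closed. We prove, by induction on the cardinality of $F$, that $\mathcal C_F$ meets $\mathcal O_{\langle F\rangle}(P)$ for every $P\in\LO(G)$.

If $H=\langle F\rangle$ is trivial, then $P\in\mathcal C_F$. Otherwise take $\chi$ and $P'$ from Lemma \ref{lem:cone}. The set $F'=F\cap\ker\chi$ is strictly smaller than $F$. By induction there is
\[
Q\in\mathcal C_{F'}\cap\mathcal O_{\langle F'\rangle}(P')\subset\mathcal O_H(P')\subset\mathcal O_H(P).
\]
Let $f,g\in F\cap Q$. Since $Q$ contains $\{\chi>0\}$, both $\chi(f)$ and $\chi(g)$ are nonnegative. If both vanish, then $g^{-1}fg^2\in Q$ because $Q\in\mathcal C_{F'}$. If not, then $\chi(g^{-1}fg^2)=\chi(f)+\chi(g)>0$, and again $g^{-1}fg^2\in Q$. Thus $Q\in\mathcal C_F$, which completes the induction.

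The nonempty compact sets $\mathcal C_F\cap\mathcal O_G(P)$ decrease as $F$ grows, so they have a common point. In this order $fg^2>g$ for all $f,g>e$, so it is Conradian.
\end{proof}

\section{Consequences}\label{sec:cons}

\subsection{Engel groups}
We need two published results. Kim and Rhemtulla \cite{KR} proved that a $d$-Engel group is locally nilpotent if each of its nontrivial finitely generated subgroups has a nontrivial finite quotient. Zelmanov \cite{Zel} proved that a torsion-free locally nilpotent $d$-Engel group is nilpotent, of class bounded in terms of $d$.

\begin{proof}[Proof of Corollary \ref{cor:engel}]
By Theorem \ref{thm:main} the group is locally indicable, so it is locally nilpotent by the first result. Left-orderable groups are torsion-free, so the second result applies.
\end{proof}

\subsection{Actions on the line and on the circle}
\begin{proof}[Proof of Corollary \ref{cor:fix}]
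If the abelianization is infinite, then $\Gamma$ maps onto $\Z$ and acts on $\R$ by translations without a fixed point. Conversely, suppose that $\Gamma$ has an action without a global fixed point. The law excludes case (2) of Theorem \ref{thm:alt}, so $\Gamma$ maps onto $\Z$. This proves (1).

For (2), recall Margulis's theorem \cite{Mar}: a group of circle homeomorphisms without nonabelian free subgroups preserves a probability measure. The rotation number is then a homomorphism $\Gamma\to\R/\Z$ whose kernel fixes the support of this measure pointwise, see \cite{Gh}. If its image is infinite, then $\Gamma$ maps onto $\Z$. Otherwise the kernel has finite index, so it is nontrivial and finitely generated. It acts faithfully on the complement of a point, hence is left-orderable, and it maps onto $\Z$ by Theorem \ref{thm:main}.
\end{proof}

\subsection{Probabilistic laws and short relations}
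\begin{proof}[Proof of Corollary \ref{cor:prob}]
Suppose that $\Gamma$ does not map onto $\Z$. Then case (2) of Theorem \ref{thm:alt} holds for a dynamical realization and every admissible $\mu$. For each nontrivial $w\in F_k$, the limit superior in (i) is therefore at most $e^{-c}<1$. Taking $k=2$ and $\mu$ uniform on a finite symmetric generating set, we find for all large $n$ two elements of word length at most $n$ with no relation of length at most $e^{cn}$. So (ii) fails as well.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad} S. I. Adian, \emph{Random walks on free periodic groups}, Math. USSR-Izv. 21 (1983), 425--434.

\bibitem{ABGK} G. Amir, G. Blachar, M. Gerasimova and G. Kozma, \emph{Probabilistic laws on infinite groups}, arXiv:2304.09144.

\bibitem{Bax} P. H. Baxendale, \emph{Lyapunov exponents and relative entropy for a stochastic flow of diffeomorphisms}, Probab. Theory Related Fields 81 (1989), 521--554.

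\bibitem{Ber} G. M. Bergman, \emph{Right orderable groups that are not locally indicable}, Pacific J. Math. 147 (1991), 243--248.

\bibitem{BH} R. G. Burns and V. W. D. Hale, \emph{A note on group rings of certain torsion-free groups}, Canad. Math. Bull. 15 (1972), 441--445.

\bibitem{CK} I. M. Chiswell and P. H. Kropholler, \emph{Soluble right orderable groups are locally indicable}, Canad. Math. Bull. 36 (1993), 22--29.

\bibitem{Con} P. Conrad, \emph{Right-ordered groups}, Michigan Math. J. 6 (1959), 267--275.

\bibitem{Der} B. Deroin, \emph{Almost-periodic actions on the real line}, Enseign. Math. 59 (2013), 183--194.

\bibitem{DKNP} B. Deroin, V. Kleptsyn, A. Navas and K. Parwani, \emph{Symmetric random walks on $\mathrm{Homeo}^+(\R)$}, Ann. Probab. 41 (2013), 2066--2089.

\bibitem{DNR} B. Deroin, A. Navas and C. Rivas, \emph{Groups, orders, and dynamics}, arXiv:1408.5805.

\bibitem{Gh} \'E. Ghys, \emph{Groups acting on the circle}, Enseign. Math. 47 (2001), 329--407.

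\bibitem{GG} G. Goffer and B. Greenfeld, \emph{Probabilistic Burnside groups}, arXiv:2306.11204.

\bibitem{HIJKW} J. Hou, H. Izeki, R. Ji, A. Karlsson and Y. Wu, \emph{Torsion subgroups and fixed-point rigidity in CAT(0) geometry}, arXiv:2603.26158.

\bibitem{HL} J. Hyde and Y. Lodha, \emph{Finitely generated infinite simple groups of homeomorphisms of the real line}, Invent. Math. 218 (2019), 83--112.

\bibitem{KR} Y. K. Kim and A. H. Rhemtulla, \emph{On locally graded groups}, in: Groups---Korea '94, de Gruyter, 1995, 189--197.

\bibitem{Lin} P. A. Linnell, \emph{Left ordered groups with no non-abelian free subgroups}, J. Group Theory 4 (2001), 153--168.

\bibitem{LM} P. Longobardi and M. Maj, \emph{Semigroup identities and Engel groups}, in: Groups St Andrews 1997 in Bath, II, Cambridge Univ. Press, 1999, 527--531.

\bibitem{LMR} P. Longobardi, M. Maj and A. H. Rhemtulla, \emph{Groups with no free subsemigroups}, Trans. Amer. Math. Soc. 347 (1995), 1419--1427.

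\bibitem{LZ} T. J. Lyons and W. A. Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988), 249--271.

\bibitem{Mal} D. Malicet, \emph{Random walks on $\mathrm{Homeo}(S^1)$}, Comm. Math. Phys. 356 (2017), 1083--1116.

\bibitem{Mar} G. Margulis, \emph{Free subgroups of the homeomorphism group of the circle}, C. R. Acad. Sci. Paris S\'er. I Math. 331 (2000), 669--674.

\bibitem{Mor} D. W. Morris, \emph{Amenable groups that act on the line}, Algebr. Geom. Topol. 6 (2006), 2509--2518.

\bibitem{Nav} A. Navas, \emph{Group actions on 1-manifolds: a list of very concrete open questions}, in: Proceedings of the ICM, Rio de Janeiro 2018, Vol. III, World Scientific, 2018, 2035--2062.

\bibitem{Thu} W. P. Thurston, \emph{A generalization of the Reeb stability theorem}, Topology 13 (1974), 347--352.

\bibitem{Zel} E. I. Zelmanov, \emph{On some problems of group theory and Lie algebras}, Math. USSR-Sb. 66 (1990), 159--168.

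\end{thebibliography}
\end{document}
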